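\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jp}[1]{\langle #1\rangle}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Rough potentials of Coulomb size]
{Absolute continuity and Strichartz estimates for rough potentials of Coulomb size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the operator $H=-(\nabla-iA)^2+V$ on $\R^n$, in the Coulomb gauge, under assumptions on the size of the potentials alone. If $|A|+|V|=o(1/|x|)$, we prove that $H$ has no singular continuous spectrum. This extends a one dimensional theorem of Remling to every dimension. For $n\ge3$, each non-endpoint Strichartz estimate holds as soon as $|x||A|$ and $|x|^2|V|$ are small, with no summability and no condition on the magnetic field. The endpoint estimate and Kato smoothing both fail in this class. The proofs rest on a multiplier estimate for the associated wave equation.
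\end{abstract}

\maketitle

\section{Introduction}

The long time behaviour of a perturbed dispersive equation is usually deduced from a weighted $L^2$ bound for the resolvent, or from the corresponding smoothing estimate. Such a bound excludes singular spectrum and, together with the free theory, yields Strichartz estimates. The standard proofs ask the potentials either to decay slightly faster than $1/|x|$ or to have decaying derivatives. This paper treats potentials of Coulomb size that have neither property.

We consider the equation $i\partial_tu=Hu$ on $\R^n$, where
\[
H=-\nabla_A^2+V,\qquad \nabla_A=\nabla-iA,
\]
and $A:\R^n\to\R^n$, $V:\R^n\to\R$ are measurable. For $n\ge3$ the Strichartz estimates read
\begin{equation}\label{eq:str}
\|e^{-itH}f\|_{L^pL^q}\le C\|f\|_{L^2},\qquad \frac2p=\frac n2-\frac nq,\quad 2\le p\le\infty,
\end{equation}
where $L^pL^q=L^p(\R_t;L^q(\R^n_x))$. Such couples $(p,q)$ are called admissible, and $p=2$ is the endpoint. For $H=-\Delta$ all these estimates hold \cite{KT}.

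D'Ancona, Fanelli, Vega and Visciglia \cite{DFVV} proved \eqref{eq:str}, with a variant at the endpoint when $n=3$, for non-trapping and repulsive potentials such that $\dv A=0$ and
\begin{equation}\label{eq:sum}
\sum_{j}2^j\sup_{|x|\sim2^j}|A|+\sum_j2^{2j}\sup_{|x|\sim2^j}|V|<\infty .
\end{equation}
They suggested that $|A|\sim1/|x|$ is the critical decay. Summability of $A$ as in \eqref{eq:sum}, or faster decay, is also assumed in \cite{DA,EGS,Go,MMT}. Counterexamples with slower than critical decay were given in \cite{FG,GVV}. The positive results known to us at or beyond the critical decay of $A$, or beyond that of $V$, use more structure, such as smoothness and homogeneity \cite{JZ}, or symbol bounds and repulsivity \cite{Mi}.

Without such structure, even the spectral type of $H$ is in question. Kato \cite{Ka} showed that a potential $V=o(1/|x|)$ produces no positive eigenvalues. The classical theorems on the singular continuous spectrum need more, namely a short range condition like $\sum2^j\sup_{|x|\sim2^j}|V|<\infty$, or bounds on derivatives \cite{Ag,AH,Mou}. In dimension one the gap is closed. There $V=o(1/|x|)$ gives purely absolutely continuous positive spectrum by Remling's theorem \cite{Re}, and $V=O(1/|x|)$ gives no singular continuous spectrum by Kiselev's \cite{Ki}; see also \cite{CK,DK}. In higher dimensions, Simon \cite{Si} conjectured that the absolutely continuous spectrum persists under much slower decay. The results in this direction that we know assume oscillation, randomness or some regularity, see e.g.\ \cite{Bo,De,Pe}. As far as we know, the absence of singular continuous spectrum for $V=o(1/|x|)$ was open for every $n\ge2$.

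Throughout the paper $\|\cdot\|$ is the $L^2$ norm or the $L^2$ operator norm, $D=-i\nabla$, $\hat x=x/|x|$, and $\FF$ is the Fourier transform. We always assume that, for some $C_0$,
\begin{equation}\label{eq:form}
\dv A=0,\qquad \int(|A|^2+|V|)|f|^2\le\tfrac1{10}\|\nabla f\|^2+C_0\|f\|^2\quad(f\in H^1).
\end{equation}
Then $H$ is selfadjoint with form domain $H^1$. Our first result is the following.

\begin{theorem}\label{thm:ac}
Let $n\ge2$. There is $\epsilon_0=\epsilon_0(n)>0$ with the following property. Assume \eqref{eq:form} and, for some $E\ge0$,
\[
\limsup_{|x|\to\infty}|x||A(x)|\le\epsilon_0,\qquad
\limsup_{|x|\to\infty}|x||V(x)|\le\epsilon_0\sqrt E .
\]
Then $H$ has no singular continuous spectrum in $(E,\infty)$, and $[E,\infty)\subset\sigma_{ac}(H)$. In particular,
\[
|A|+|V|=o(1/|x|)\quad\Longrightarrow\quad\sigma_{sc}(H)=\emptyset,\quad\sigma_{ac}(H)=[0,\infty).
\]
\end{theorem}

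\begin{remark}
Together with \cite{Ka}, this shows that $-\Delta+V$ is purely absolutely continuous on $(0,\infty)$ for every bounded $V=o(1/|x|)$. The Coulomb rate is optimal. For any $h(r)\to\infty$, the example of \cite{Ki}, read radially in $\R^3$, has $|V|\le h(|x|)/(1+|x|)$ and nonempty singular continuous spectrum. When $V$ is only $O(1/|x|)$, the theorem applies at high energies, and we leave the low energies open.
\end{remark}

The same potentials also preserve the Strichartz estimates away from the endpoint.

\begin{theorem}\label{thm:str}
Let $n\ge3$ and let $(p,q)$ be admissible, with $p>2$.

(i) There are $\delta,C>0$, depending only on $n$ and $p$, such that if $\dv A=0$ and, for some $E\ge0$,
\begin{equation}\label{eq:size}
|A(x)|\le\frac{\delta}{|x|},\qquad|V(x)|\le\frac{\delta}{|x|^2}+\frac{\delta\sqrt E}{|x|},
\end{equation}
then \eqref{eq:str} holds for all $f\in\Ran\one_{[E,\infty)}(H)$. When $E=0$, this means all $f\in L^2$.

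(ii) Assume \eqref{eq:form} and $|A|+|V|=o(1/|x|)$, with no smallness. If $K\subset(0,\infty)$ is compact and contains no eigenvalue, then \eqref{eq:str} holds on $\Ran\one_K(H)$.
\end{theorem}

\begin{remark}
If $A=0$ and $V=o(1/|x|)$ is bounded, the two parts and \cite{Ka} give every non-endpoint estimate on $\Ran\one_{[E,\infty)}(H)$, for every $E>0$. Theorem \ref{thm:str} does not contain the result of \cite{DFVV}, which allows large $A$ at all energies.
\end{remark}

The restriction $p>2$ is necessary, and Theorem \ref{thm:str} cannot be obtained from Kato smoothing.

\begin{theorem}\label{thm:end}
Let $n\ge3$ and $\delta>0$. There is a smooth $A$ with $\dv A=0$, $|A|\le\delta/|x|$ and $A=o(1/|x|)$ such that, for $V=0$, both estimates
\[
\|e^{-itH}f\|_{L^2L^{2n/(n-2)}}\le C\|f\|,\qquad\||x|^{-1}e^{-itH}f\|_{L^2L^2}\le C\|f\|
\]
are false.
\end{theorem}

A rough potential of Coulomb size can reflect a monochromatic wave coherently over many dyadic scales. This is the mechanism behind Theorem \ref{thm:end}. It cannot do the same to a short pulse. Our main tool, Proposition \ref{pro:shell}, says that a solution of $v_{\tau\tau}+Hv=0$ which starts on a thin outgoing shell stays close to it. The proof combines Morawetz's dilation identity \cite{Mor} with a ghost weight in the sense of Alinhac \cite{Al}, and it removes a compact region by shrinking the energy window, as in \cite{Mou}. It follows that suitable spectral measures have square integrable Fourier transforms. That averaging in energy overcomes resonant reflection is familiar from the one dimensional theory \cite{CK,Re}.

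For Theorem \ref{thm:str} we cut space-time into boxes on which the potentials are perturbative, following \cite{ST}. The difficulty is to sum over the boxes. We do this by showing that the dispersion in the direction of propagation survives, so that a wave concentrated in one box cannot concentrate again in a distant one.

\section{Proof of Theorem \ref{thm:ac}}\label{sec:ac}

By scaling we can work near the energy $1$. Fix $0<\sigma\le1/50$ and put $\epsilon=c_n\sigma$, where the small constant $c_n$ is chosen in Proposition \ref{pro:shell}. Besides \eqref{eq:form}, we assume that for some $r_0\ge1$ and $0<\ell\le1/10$, with $J_k=[1-k\ell,1+k\ell]$,
\begin{gather}
|A|+|V|\le\epsilon/|x|\quad\text{for }|x|\ge r_0,\label{eq:far}\\
\|f\|_{loc}^2:=\int_{|x|\le2r_0}|\nabla f|^2+(1+|A|^2+|V|)|f|^2\le\epsilon\|f\|^2\quad\text{on }\Ran\one_{J_3}(H).\label{eq:near}
\end{gather}
Constants written $C$ depend only on $n$. Those implicit in $\lesssim$ may also depend on $\sigma,C_0,r_0,\ell$, on exponents and on fixed cutoffs, but not otherwise on $A,V$. The assumptions are invariant under complex conjugation, which changes $A$ to $-A$ and reverses time.

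Let $\HH=\Ran\one_{J_2}(H)$. Fix real functions $\psi,\lambda\in C_c^\infty(\R)$ with $\psi=1$ on $J_1$, $\supp\psi\subset J_2$, and $\lambda(z)=\sqrt z$ on $J_2$. Put $\Lambda=\lambda(H)$, so that $H=\Lambda^2$ on $\HH$, and write
\[
|\partial f|^2=|f|^2+|\Lambda f|^2+|\nabla f|^2 .
\]
Since $\dv A=0$, we have $H=-\Delta+W$ with $W=2iA\cdot\nabla+|A|^2+V$, and
\begin{equation}\label{eq:W}
|Wf|\le2\epsilon|x|^{-1}(|f|+|\nabla f|)\quad\text{for }|x|\ge r_0 .
\end{equation}
In particular, functions in the domain of $H$ are locally $H^2$ in $|x|>r_0$.

\begin{lemma}\label{lem:comm}
If $\theta\in C_c^\infty(\R)$ and $m(x)$ is Lipschitz, then
\begin{equation}\label{eq:comm}
\|[m,\theta(H)]\|_{L^2\to H^1}\lesssim\|\nabla m\|_\infty .
\end{equation}
For $m=\jp{(x-x_0)/d}$ with $d\ge1$, we have $\|m^{\pm1}\theta(H)f\|_{H^1}\lesssim\|m^{\pm1}f\|$, and
\begin{equation}\label{eq:speed}
\|m\,\partial e^{i\tau\Lambda}f\|+\|m\,e^{i\tau H}f\|\lesssim\|mf\|+|\tau|d^{-1}\|f\|,\qquad f\in\HH .
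\end{equation}
\end{lemma}

\begin{proof}
The operator $[m,H]=\nabla m\cdot\nabla_A+\nabla_A\cdot\nabla m$ maps $H^1$ to $H^{-1}$ with norm $\lesssim\|\nabla m\|_\infty$. For bounded $z$, the resolvent $(H-z)^{-1}$ maps $H^{-1}$ to $H^1$ with norm $\lesssim|\operatorname{Im}z|^{-1}$. So \eqref{eq:comm} follows from the Helffer--Sj\"ostrand formula, first for bounded $m$ and then in general by truncation. The weighted bounds follow from $m\theta m^{-1}=\theta+[m,\theta]m^{-1}$ and $m^{-1}\theta m=\theta+m^{-1}[\theta,m]$, where $\theta=\theta(H)$. For \eqref{eq:speed} use also $\|[m,e^{i\tau B}]\|\le|\tau|\|[m,B]\|$ with $B=\Lambda,\Lambda^2$.
\end{proof}

We now define an energy adapted to a shell of centre $y$, radius $\tau$ and width $d$. Put
\[
r=|x-y|,\quad\omega=\frac{x-y}r,\quad s=\tau-r,\quad w=\sqrt{d^2+s^2},\quad\beta=\Big(\frac{w-s}d\Big)^\sigma .
\]
With primes denoting derivatives in $s$,
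\begin{equation}\label{eq:beta}
\beta'=-\sigma\beta/w,\qquad(\beta w)'=(s/w-\sigma)\beta\le\beta,\qquad(d/2w)^\sigma\le\beta\le(2w/d)^\sigma .
\end{equation}
The energy is the quadratic form
\[
\EE_\tau(f)=\frac1d\int\beta\,\big(w|\partial f|^2+r|\nabla f-i\omega\Lambda f|^2\big)\,dx .
\]

\begin{proposition}\label{pro:shell}
If $c_n$ is small enough, there is $d_0\lesssim1$ such that, for $\tau\ge R\ge d\ge d_0$, $|y|\le R/100$ and $f\in\HH$ with $|x|f\in L^2$,
\[
\EE_\tau\big(e^{-i(\tau-R)\Lambda}f\big)\le C(\tau/R)^\sigma\,\EE_R(f).
\]
\end{proposition}

\begin{proof}
The function $v=e^{-i(\tau-R)\Lambda}f$ solves $v_{\tau\tau}+Hv=0$, and $v_\tau=-i\Lambda v$. Set
\begin{gather*}
Gv=\nabla v+\omega v_\tau,\qquad\partial_+v=v_\tau+\omega\cdot\nabla v,\qquad\NN=\int\beta w|\partial v|^2,\\
e=\tfrac12(|v_\tau|^2+|\nabla v|^2),\qquad e_H=\tfrac12(|v_\tau|^2+|\nabla_Av|^2+V|v|^2).
\end{gather*}
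We take $d_0\ge100r_0$ and enlarge it when needed. On $\Omega=\{|x|\le\tau/2\}$ we have $0.49\,\tau\le w\le2\tau$, and $\beta$ is comparable to $\beta_*=(d/\tau)^\sigma$. Choose a smooth $0\le\eta_0\le1$ supported in $|x|>1/4$ and equal to $1$ for $|x|\ge1/2$. Put $\eta=\eta_0(x/\tau)$ and $\zeta=\eta_0(x/4r_0)$.

\emph{Step 1: two auxiliary bounds.} By \eqref{eq:beta}, the weight $m=(\beta w)^{1/2}$ satisfies $m^2\ge d/2$ and $|\nabla m|\le Cd^{-1/2}$. We can write $v=\theta(H)v_\tau$ with $|\theta|\le2$. For $d_0$ large, \eqref{eq:comm} then gives $\|mv\|\le3\|mv_\tau\|$. Hence
\begin{equation}\label{eq:N}
\NN\le C\int\beta w\,e .
\end{equation}
Next take $0\le\theta\le1$ supported in $J_3$ and equal to $1$ on $J_2$. On $|x|\le2r_0$,
\[
v=\theta(H)(1-\eta)v+[1-\eta,\theta(H)]v .
\]
By \eqref{eq:near} and \eqref{eq:comm}, $\|v\|_{loc}^2\le2\epsilon\|(1-\eta)v\|^2+\epsilon\tau^{-1}\|v\|^2$ for $d_0$ large. The same holds for $v_\tau$. Using \eqref{eq:far} on the rest of $\Omega$, we get
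\begin{equation}\label{eq:loc}
\beta_*\int_{|x|\le2r_0}|\partial v|^2+\beta_*\int_\Omega\big(|e_H-e|+|v_\tau||Av|\big)\le C\epsilon\,\NN/\tau .
\end{equation}

\emph{Step 2: the multiplier identity.} For real, locally Lipschitz $a$, $b=(b_1,\dots,b_n)$ and $c$, define
\begin{align*}
\mathcal B(a,b,c)={}&a_\tau e+\re\bar v_\tau(b_\tau-\nabla a)\cdot\nabla v+(c-\tfrac12\dv b)(|v_\tau|^2-|\nabla v|^2)\\
&-\re\sum_{j,k}\partial_jb_k\,\partial_j\bar v\,\partial_kv+\re v(c_\tau\bar v_\tau-\nabla c\cdot\nabla\bar v).
\end{align*}
If $a,b,c$ are supported in $|x|>r_0$, integration by parts gives
\begin{multline}\label{eq:id}
\frac d{d\tau}\int ae+\re\bar v_\tau(b\cdot\nabla v+cv)\\
=\int\mathcal B(a,b,c)-\re\int\overline{Wv}\,(av_\tau+b\cdot\nabla v+cv).
\end{multline}
Our multipliers grow at most like $|x|^{1+\sigma}$, so by \eqref{eq:speed} there is no contribution from infinity. For compactly supported $a$, testing the equation with $av_\tau$ gives instead
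\begin{equation}\label{eq:idH}
\frac d{d\tau}\int ae_H=\int a_\tau e_H-\re\bar v_\tau\nabla a\cdot\nabla_Av .
\end{equation}
From now on
\[
a=\beta(w+r),\qquad b=\beta(x-y),\qquad c=\tfrac{n-1}2\beta .
\]
Then $ae+\re\bar v_\tau b\cdot\nabla v=\beta we+\frac12\beta r|Gv|^2$. We also have
\begin{gather*}
a_\tau=(\beta w)'+\beta'r,\qquad b_\tau-\nabla a=\big(2\beta'r+(\beta w)'-\beta\big)\omega,\\
\partial_jb_k=\beta\delta_{jk}-\beta'r\omega_j\omega_k .
\end{gather*}
Collecting terms and using \eqref{eq:beta}, we find for $d_0$ large
\begin{equation}\label{eq:bulk}
\begin{split}
\mathcal B(a,b,c)&=\beta'r|\partial_+v|^2+\tfrac12\big((\beta w)'-\beta\big)|Gv|^2+\tfrac{n-1}2\beta'\re v\,\overline{\partial_+v}\\
&\le-\sigma\frac{\beta r}w|\partial_+v|^2+\epsilon\beta|\partial v||\partial_+v| .
\end{split}
\end{equation}

\emph{Step 3: modification near the origin.} Inside $\Omega$ we move the centre of the dilation to $0$ and cut it off. Put $\tilde b=\eta b+\beta\zeta(1-\eta)x$, $\tilde c=\zeta c$, and
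\[
\mathcal G(\tau)=\int(1-\eta)ae_H+\eta ae+\re\bar v_\tau(\tilde b\cdot\nabla v+\tilde cv).
\]
The difference $\tilde b-b=\beta[(1-\eta)y-(1-\zeta)x]$ is supported in $\Omega$ and is at most $\beta w/10$. By \eqref{eq:loc},
\[
\Big|\mathcal G-\int\beta we+\tfrac12\beta r|Gv|^2\,dx\Big|\le\frac1{10}\int\beta we+C(\epsilon+d^{-1})\NN .
\]
In view of \eqref{eq:N}, $\mathcal G$ is comparable to $d\,\EE_\tau(v)\ge\NN$, with constants depending only on $n$.

We differentiate $\mathcal G$, applying \eqref{eq:idH} to $(1-\eta)a$ and \eqref{eq:id} to $(\eta a,\tilde b,\tilde c)$. The first derivatives of $(1-\eta)a$ are at most $C\beta_*$. So by \eqref{eq:loc} the right side of \eqref{eq:idH} differs from $\int\mathcal B((1-\eta)a,0,0)$ by at most $C\epsilon\NN/\tau$. The function $\tilde c-c$ and the first derivatives of $\tilde b-b$ and $\tilde c-c$ are bounded by
\[
C\beta_*\big(R\tau^{-1}\one_\Omega+\one_{|x|\le2r_0}\big).
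\]
Hence replacing $\mathcal B(a,\tilde b,\tilde c)$ by $\mathcal B(a,b,c)$ costs at most $C(R\tau^{-2}+\epsilon\tau^{-1})\NN$.

Finally, the multiplier paired with $Wv$ is
\[
\beta\big[\eta r\,\partial_+v+\eta wv_\tau+\zeta(1-\eta)x\cdot\nabla v+\tfrac{n-1}2\zeta v\big].
\]
The first term in brackets is at most $2|x||\partial_+v|$, and the other three are at most $C|x|w\tau^{-1}|\partial v|$. By \eqref{eq:W} and \eqref{eq:bulk},
\[
\frac{d\mathcal G}{d\tau}\le\int\Big(-\sigma\frac{\beta r}w|\partial_+v|^2+C\epsilon\beta|\partial v||\partial_+v|\Big)+C\Big(\frac\epsilon\tau+\frac R{\tau^2}\Big)\NN .
\]

\emph{Step 4: conclusion.} On $\Omega$ the integrand is at most $C\epsilon\tau^{-1}\beta w|\partial v|^2$. Outside $\Omega$ we have $r\ge\tau/3$, and completing the square bounds it by $C\epsilon^2(\sigma\tau)^{-1}\beta w|\partial v|^2$. Since $\epsilon=c_n\sigma$, for $c_n$ small we obtain
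\[
\frac{d\mathcal G}{d\tau}\le\Big(\frac\sigma\tau+\frac{CR}{\tau^2}\Big)\mathcal G .
\]
Gronwall's inequality ends the proof.
\end{proof}

Take $y=0$ and $d=R\ge d_0$. Then $\EE_R(f)\lesssim\|\jp{x/R}f\|^2$ by Lemma \ref{lem:comm}, while $\beta(w+r)\gtrsim\tau(d/\tau)^\sigma$. After a shift in time we get, for $v(\tau)=e^{-i\tau\Lambda}f$, $f\in\HH$ and $\tau\ge0$,
\begin{equation}\label{eq:cent}
\int\Big\langle\frac{|x|-\tau}R\Big\rangle^{1-\sigma}|v|^2dx+\Big\langle\frac\tau R\Big\rangle^{1-\sigma}\|\nabla v-i\hat x\Lambda v\|^2\lesssim\Big\langle\frac\tau R\Big\rangle^{\sigma}\Big\|\Big\langle\frac xR\Big\rangle f\Big\|^2 .
\end{equation}
By conjugation, the bound on the first term also holds for $v(-\tau)$.

\begin{proposition}\label{pro:mu}
The spectrum of $H$ in $J_1$ is purely absolutely continuous. Moreover, for $T\ge R\ge d_0$, $t_0\in\R$ and any interval $J$,
\begin{gather}
\|\jp{x/R}^{-1}\psi(H)\one_J(H)\|^2\lesssim(R|J|)^{1-2\sigma},\label{eq:proj}\\
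\frac1R\int_{t_0}^{t_0+T}\|\jp{x/R}^{-1}e^{-itH}\psi(H)f\|^2dt\lesssim(T/R)^{2\sigma}\|f\|^2 .\label{eq:smoo}
\end{gather}
\end{proposition}

\begin{proof}
Let $f=\psi(H)g$ with $\|\jp{x/R}g\|\le1$, and let $\mu$ be the spectral measure of $\Lambda$ at $f$. Put $L=T/R$. For $\tau\in[T,2T]$ and $\tau'\in[3T,4T]$, split
\[
\FF\mu(\tau+\tau')=\int v(\tau)\,\overline{v(-\tau')}\,dx=I_1+I_2
\]
according to $|x|\le5T/2$ or $|x|>5T/2$. By Cauchy--Schwarz and \eqref{eq:cent},
\[
|I_1|^2\lesssim L^\sigma\int_{|x|\le5T/2}\Big\langle\frac{|x|-\tau}R\Big\rangle^{\sigma-1}|v(-\tau')|^2dx .
\]
The integral of the weight in $\tau$ is $\lesssim RL^\sigma$. The mass of $v(-\tau')$ in $|x|\le5T/2$ is $\lesssim L^{2\sigma-1}$, again by \eqref{eq:cent}. Thus $\int|I_1|^2d\tau\lesssim RL^{4\sigma-1}$. Exchanging the roles of the two factors gives $\int|I_2|^2d\tau'\lesssim RL^{4\sigma-1}$. Averaging in the remaining variable, we obtain
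\[
\int_{9T/2}^{11T/2}|\FF\mu(\tau)|^2d\tau\lesssim R\,(T/R)^{4\sigma-1},\qquad T\ge R .
\]
As $|\FF\mu|$ is even and bounded, $\FF\mu\in L^2(\R)$, and $\mu$ is absolutely continuous. The vectors $g$ span a dense subspace, so the first claim follows.

The same bound gives $\int_{-T}^T|\FF\mu|\lesssim R(T/R)^{2\sigma}$. By comparison with the Fej\'er kernel, an interval of length $1/T$ has $\mu$-measure $\lesssim(R/T)^{1-2\sigma}$. This is the adjoint form of \eqref{eq:proj}; the case $R|J|\ge1$ is trivial.

For \eqref{eq:smoo} we may take $t_0=0$. Insert a Schwartz function $\chi(t/T)$ with $|\chi|\ge1$ on $[0,1]$ and $\FF\chi$ compactly supported. By Plancherel's theorem in $t$ and \eqref{eq:proj}, the left side is
\[
\lesssim R^{-1}T^2(R/T)^{1-2\sigma}\int\|(\FF\chi)(T(z+H))f\|^2dz\lesssim(T/R)^{2\sigma}\|f\|^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
Take $\sigma=1/50$ and $\epsilon_0=\epsilon/4$. Suppose $k^2>E$ is not an eigenvalue, and replace $A,V$ by
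\begin{equation}\label{eq:scale}
k^{-1}A(x/k),\qquad k^{-2}V(x/k).
\end{equation}
Then $1$ is not an eigenvalue, and \eqref{eq:far} holds for some $r_0$. Let $\chi\in C_c^\infty$ be real and equal to $1$ on $|x|\le2r_0$. The form of $H$ at $\chi f$ equals $\re\jp{Hf,\chi^2f}+\|f\nabla\chi\|^2$. By \eqref{eq:form}, on $\Ran\one_{J_3}(H)$ we therefore have
\[
\|f\|_{loc}^2\le C'\|f\|\,\|f\|_{L^2(\supp\chi)},
\]
with $C'$ independent of $\ell$. Now $\one_{\supp\chi}\one_{[0,2]}(H)$ is compact, and $\one_{J_3}(H)\to0$ strongly as $\ell\to0$. So \eqref{eq:near} holds for small $\ell$, and Proposition \ref{pro:mu} applies.

Thus every point of $(E,\infty)$ outside a countable set has a neighbourhood with purely absolutely continuous spectrum. A countable set carries no singular continuous measure. Since $A,V$ vanish at infinity, the essential spectrum is $[0,\infty)$, and all the statements follow.
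\end{proof}

\section{Proof of Strichartz estimates}\label{sec:str}

We keep the assumptions \eqref{eq:form}, \eqref{eq:far}, \eqref{eq:near}, now with $n\ge3$, and set $p_0=2+4/n$. The main step is the estimate at a fixed energy.

\begin{proposition}\label{pro:unit}
Let $(p,q)$ be admissible with $2<p<p_0$. If $\sigma$ is small enough in terms of $n$ and $p$, then $\|e^{-itH}\psi(H)f\|_{L^pL^q}\lesssim\|f\|$.
\end{proposition}

We use the free estimates \cite{KT} and three further known facts. For a dyadic cube $P$ in frequency space, let $g_P=\one_P(D)g$ and $c_P(g)=|P|^{1/2-1/s}\|\FF g\|_{L^s(P)}$.

(a) If $r>\frac{n+3}{n+1}$, there is $s\in(1,2)$ such that, for cubes $P,P'$ of side $l$ at distance comparable to $l$,
\[
\|e^{it\Delta}g_P\,e^{it\Delta}g'_{P'}\|_{L^r(\R^{1+n})}\lesssim l^{\,n-(n+2)/r}c_P(g)\,c_{P'}(g').
\]
This is Tao's bilinear theorem \cite{Ta}, interpolated with the trivial $L^\infty$ bound.

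(b) If $1<s<2<b$, then $\sum_Pc_P(g)^b\lesssim\|g\|^b$ \cite{BV}.

(c) If the $F_j$ have Fourier supports in parallelepipeds whose doubles have bounded overlap, then $\|\sum F_j\|_{L^r}^r\lesssim\sum\|F_j\|_{L^r}^r$ for $1\le r\le2$ \cite{TVV}.

Fix $\Phi$ such that $\FF\Phi\in C_c^\infty$ is real, even and equal to $1$ on $[-1,1]^n$. A \emph{packet} of width $\rho$ and centre $(x_0,\xi_0)$ is a function
\[
\phi(x)=\rho^{-n/2}e^{i\xi_0\cdot x}\Phi((x-x_0)/\rho).
\]
The next lemma adapts the refined Strichartz inequality of \cite{BV,KV} to approximate solutions.

\begin{lemma}\label{lem:inv}
There is $\alpha=\alpha(n)>0$ with the following property. Let $I$ be an interval of length $R$, and $0<\gamma\le1/2$. Suppose that for $t$ in the triple $3I$, and for all packets $\phi$ of width at most $\sqrt R$,
\[
\|u(t)\|+R\|(i\partial_t+\Delta)u(t)\|\le1,\qquad|\jp{u(t),\phi}|\le\gamma .
\]
Then $\|u\|_{L^{p_0}(I\times\R^n)}\le C\gamma^\alpha$.
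\end{lemma}

\begin{proof}
Scale to $R=1$, and multiply $u$ by a time cutoff supported in $3I$ and equal to $1$ on $I$. Then $e^{-it\Delta}u\in H^1(\R;L^2)$, so
\[
u=\int e^{izt}e^{it\Delta}g^z\,dz,\qquad\int\jp z^2\|g^z\|^2dz\lesssim1 .
\]
The part $|z|>\gamma^{-2}$ is $O(\gamma)$ in $L^{p_0}_{t,x}\cap L^\infty L^2$, and we discard it. What remains satisfies $|\jp{u(t),\phi}|\lesssim\gamma$ for all $t$, and $\|u\|_{L^2_{t,x}}+\|u\|_{L^{p_0}_{t,x}}\lesssim1$.

Take a Whitney decomposition $u^2=\sum u_Pu_{P'}$, stopped at unit scale. The cubes in a pair have the same side $l\ge1$ and distance $\lesssim l$. For $l>1$ their distance is at least a large multiple of $l$. Put $r_*=p_0/2$.

For each fixed $l$ we apply (c) in the space variables. All scales $l\ge1/\gamma$ can be treated together by (c) in space-time. Indeed, the Fourier support of $u_Pu_{P'}$ then lies in a parallelepiped over $P+P'$, on whose double $|\tau+|\xi|^2/2|$ is comparable to $l^2$. Hence
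\[
\|u\|_{L^{p_0}}^2\lesssim\log(1/\gamma)\Big(\sum\|u_Pu_{P'}\|_{L^{r_*}}^{r_*}\Big)^{1/r_*}.
\]

Let $\tilde u_P=(\FF\Phi)((D-\xi_P)/l)u$, where $\xi_P$ is the centre of $P$. By hypothesis $|\tilde u_P|\lesssim\gamma l^{n/2}$. Also $u_P=\one_P(D)\tilde u_P$, and $\one_P(D)$ is bounded on $L^a$ for $1<a<\infty$. So the pairs with $l=1$ contribute to the sum at most a multiple of
\[
\sum_P\|\tilde u_P\|_{L^{p_0}}^{p_0}\lesssim\gamma^{p_0-2}\sum_P\|\tilde u_P\|_{L^2}^2\lesssim\gamma^{p_0-2}.
\]
For $l>1$, fix $\frac{n+3}{n+1}<r<r_*$ and a large $a<\infty$, and put $c_P=\int c_P(g^z)dz$. From (a), and by interpolating the $L^{p_0}$ and $L^\infty$ bounds for $\tilde u_P$, we have
\[
\|u_Pu_{P'}\|_{L^r}\lesssim l^{\,n-(n+2)/r}c_Pc_{P'},\qquad\|u_Pu_{P'}\|_{L^a}\lesssim\gamma\,l^{\,n-(n+2)/a}.
\]
Therefore $\|u_Pu_{P'}\|_{L^{r_*}}\lesssim\gamma^\vartheta(c_Pc_{P'})^{1-\vartheta}$, where $1/r_*=(1-\vartheta)/r+\vartheta/a$. For $a$ large we have $r_*(1-\vartheta)>1$, and the sum converges by (b) and Minkowski's inequality.
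\end{proof}

Next we pass from the wave group to the Schr\"odinger group. Fix a real nonzero $g\in C_c^\infty(-\frac1{10},\frac1{10})$, and write $g(k)=\int\check g(s)e^{isk}ds$. For $t\ge1$ and $f\in\HH$, put
\[
g_\kappa=g(\sqrt t(\Lambda-\kappa)),\qquad f_\kappa=e^{-2it\kappa\Lambda}g_\kappa f,\qquad d\nu=\sqrt t\,d\kappa .
\]
Note that $f_\kappa=0$ unless $\frac12\le\kappa\le2$. For a linear operator $Y$, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
\int\|Yg_\kappa f\|^2d\nu=2\pi\int|\check g(s)|^2\,\|Ye^{is\sqrt t\Lambda}f\|^2ds .
\end{equation}

\begin{lemma}\label{lem:trans}
If $Y$ is bounded on $L^2$, then
\[
\|Ye^{-itH}f\|^2\lesssim\int\|Yf_\kappa\|^2d\nu+t\,\|[Y,\Lambda]\|^2\|f\|^2 .
\]
\end{lemma}

\begin{proof}
By the spectral theorem, $\int e^{it\kappa^2}g_\kappa f_\kappa\,d\nu=c\,e^{-itH}f$, where $c=\int g(s)^2e^{is^2}ds\ne0$. Apply $Y$ and commute it with $g_\kappa$. The map $h\mapsto(g_\kappa h)_\kappa$ is a multiple of an isometry into $L^2(d\nu;L^2)$. Its adjoint is thus bounded, which gives the first term. The remainder is
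\[
\int\check g(s)\,[Y,e^{is\sqrt t\Lambda}]\Big(\int e^{-is\sqrt t\kappa}e^{it\kappa^2}f_\kappa\,d\nu\Big)ds .
\]
The commutator has norm at most $|s|\sqrt t\,\|[Y,\Lambda]\|$, and the inner integral has norm $\lesssim\|f\|$ in $L^2(ds;L^2)$.
\end{proof}

We now decompose phase space. Fix a dyadic $R_0\ge2d_0$ and a partition of unity
\[
1=\chi_0(x)+\sum_{\chi}\ \sum_{R\ge R_0\text{ dyadic}}\chi(x/R).
\]
Here $\chi_0\in C_c^\infty$, and $\chi$ runs over finitely many real smooth functions. Each is supported in a set $\{\frac12<|x|<2,\ |\hat x-e|<10^{-3}\}$ with $|e|=1$. Given $\chi$, choose a real $m_+\in C_c^\infty(\{\xi\ne0:|\hat\xi-e|<2\cdot10^{-3}\})$ equal to $1$ near
\[
\{\kappa\hat x:\tfrac12\le\kappa\le2,\ x\in\supp\chi\}.
\]
Put $m_-(\xi)=m_+(-\xi)$ and $m_0=1-m_+-m_-$. This splits the identity into finitely many \emph{families}
\[
X_R=\chi(x/R)\,m_\iota(D),\qquad R\ge R_0,
\]
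of type $\iota\in\{+,0,-\}$, and the \emph{central family}, whose only member is $X_{R_0}=\chi_0$.

For a non-central family, \eqref{eq:W} and the rapid decay of the kernel of $m_\pm(D)$ give
\begin{equation}\label{eq:X}
\|[\Delta,X_R]f\|+\|X_RWf\|\lesssim R^{-1}\|\jp{x/R}^{-1}f\|_{H^1}.
\end{equation}
In the same way, the form $[X_R,H]$ is $O(1/R)$ on $H^1\times H^1$. So, as in Lemma \ref{lem:comm},
\begin{equation}\label{eq:X2}
\|[X_R,\theta(H)]\|\lesssim R^{-1}.
\end{equation}
This also holds with $X_R$ replaced by $\tilde\chi(x/R)(D-\xi_1)$, where $|\xi_1|\lesssim1$ and $\tilde\chi\in C_c^\infty(\{\frac14<|x|<4\})$ equals $1$ on $\frac13\le|x|\le3$. To see it, let $W$ and $D-\xi_1$ act on different arguments of the form.

\begin{lemma}\label{lem:pack}
Let $X_R,X_{R'}$ belong to the same family, let $t\in\R$, and put
\[
U=X_{R'}e^{-itH}\psi(H)^2X_R^*,\qquad L=\frac{\max(|t|,R,R')}{\min(R,R')} .
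\]
Then $|\jp{U\phi,\phi'}|\lesssim L^{-1/100}$ for all packets $\phi,\phi'$ of widths at most $\sqrt R$ and $\sqrt{R'}$ respectively. For the central family, $\|U\|\lesssim L^{-1/100}$.
\end{lemma}

\begin{proof}
We may assume that $L$ is large. Taking adjoints, we may assume $R\le R'$. By conjugation, which exchanges the types $+$ and $-$, we may assume $t\ge0$. If $t\le R'L^{-1/4}$, then $L=R'/R$, and \eqref{eq:speed} gives $\|U\|\lesssim(R+t)/R'\lesssim L^{-1/4}$. So we suppose from now on that
\begin{equation}\label{eq:range}
R'\le tL^{1/4},\qquad\text{and hence}\qquad L^{3/4}\le t/R\le L .
\end{equation}

\emph{Case 1: the family is central, or of type $0$ or $-$.} Let $f=\psi(H)^2X_R^*f_0$ with $\|f_0\|=1$, and let $d=R+\sqrt t$. By \eqref{eq:planch} and \eqref{eq:speed}, $\int\|\jp{x/d}g_\kappa f\|^2d\nu\lesssim1$. We apply \eqref{eq:cent} to $g_\kappa f$, with $d$ in place of $R$ and $\tau=2t\kappa\ge t$. This gives
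\begin{equation}\label{eq:rad}
\int\big(\|\one_{|x|\le t/2}f_\kappa\|^2+\|\nabla f_\kappa-i\hat x\Lambda f_\kappa\|^2\big)d\nu\lesssim(t/d)^{2\sigma-1}\lesssim L^{-1/3}.
\end{equation}

Suppose $R'\le t/100$; this includes the central family. Let $Y$ be a smooth cutoff supported in $|x|\le t/2$ and equal to $1$ on $|x|\le t/4$. Then $\|X_{R'}(1-Y)\|+\|[Y,\Lambda]\|\lesssim1/t$, and Lemma \ref{lem:trans} gives $\|U\|\lesssim L^{-1/6}$.

Suppose $R'>t/100$. On the support of the symbol of $X_{R'}$ we have $|\xi-\kappa\hat x|\gtrsim\jp\xi$. The standard elliptic estimate gives
\[
\|X_{R'}f_\kappa\|\lesssim\|(D-\kappa\hat x)f_\kappa\|+\|f_\kappa\|/R'\lesssim\|\nabla f_\kappa-i\hat x\Lambda f_\kappa\|+t^{-1/2}\|f_\kappa\| .
\]
Lemma \ref{lem:trans} with $Y=X_{R'}$, together with \eqref{eq:X2} and \eqref{eq:rad}, again gives $\|U\|\lesssim L^{-1/6}$.

\emph{Case 2: the family is of type $+$.} Put $h=X_R^*\phi$ and $f=\psi(H)^2h$. Let $\rho\le\sqrt R$ be the maximum of $1$ and the width of $\phi$. Let $x_1\in\supp\chi(\cdot/R)$ and $\xi_1\in\supp m_+$ be points nearest to the two components of the centre of $\phi$. Then
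\begin{equation}\label{eq:mom}
\|(x-x_1)h\|\lesssim\rho,\qquad\|(D-\xi_1)h\|\lesssim1/\rho .
\end{equation}
We show that the energy of $f$ is spread out, and that at time $t$ different energies occupy different shells.

First we claim that, for every interval $J$,
\begin{equation}\label{eq:band}
\|\one_J(H)f\|\lesssim(\rho|J|)^{1/12}.
\end{equation}
We may assume $J\subset J_2$ and $\rho|J|\le1$. If $|J|\le R^{-2}$, the claim follows from \eqref{eq:proj}. Otherwise let $z\in J$, and let $F$ be a unit vector in $\Ran\one_J(H)$. By \eqref{eq:X}, $\|(\Delta+z)X_RF\|\lesssim|J|+1/R$. For $0<b\le1$, separate the frequencies with $||\xi|^2-z|\le b$ from the others. This gives
\[
|\jp{F,h}|=|\jp{X_RF,\phi}|\lesssim(\rho b)^{1/2}+(|J|+1/R)/b .
\]
Optimizing in $b$ yields the bound $(\rho|J|+\rho/R)^{1/3}$. Since $\rho/R\le R^{-1/2}\le|J|^{1/4}$, \eqref{eq:band} follows.

Next put $d=\sqrt t+R/\rho$. We claim that there are a centre $y$ and a radius $R_1\ge\max(d,R/2)$, with $|y|\le R_1/100$, for which the energy of width $d$ satisfies
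\begin{equation}\label{eq:init}
\int\EE_{R_1}(g_\kappa f)\,d\nu\lesssim1 .
\end{equation}
By \eqref{eq:planch}, it is enough to prove $\EE_{R_1}(v)\lesssim\jp s^2$ for $v=e^{is\sqrt t\Lambda}f$. Let $m=\jp{(x-x_1)/d}$. By \eqref{eq:speed} and \eqref{eq:mom},
\begin{equation}\label{eq:mv}
\|m\,\partial v\|\lesssim\jp s .
\end{equation}
If $d\ge|x_1|$, this proves the claim with $y=0$ and $R_1=d$.

If $d<|x_1|$, take $R_1=|x_1|$ and $y=x_1-R_1\hat\xi_1$. Then $|y|\le R_1/100$, because the type is $+$. The weights in $\EE_{R_1}$ satisfy
\[
\beta\lesssim m,\qquad w\le dm,\qquad r\lesssim R+dm,\qquad r|\omega-\hat\xi_1|\le2dm .
\]
Consequently
\begin{equation}\label{eq:Ev}
\EE_{R_1}(v)\lesssim\|m\,\partial v\|^2+\frac Rd\,\|m\,\partial v\|\,\big(\|(D-\xi_1)v\|+\|(\Lambda-|\xi_1|)v\|\big).
\end{equation}
By \eqref{eq:mom} and the adjoint of \eqref{eq:X},
\[
\|(\Lambda-|\xi_1|)v\|\lesssim\|(H-|\xi_1|^2)h\|_{H^{-1}}\lesssim1/\rho\le d/R .
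\]
By \eqref{eq:mv}, $\|(1-\tilde\chi(x/R))(D-\xi_1)v\|\lesssim\jp sd/R$. Commuting $\tilde\chi(x/R)(D-\xi_1)$ through $e^{is\sqrt t\Lambda}\psi(H)^2$ by means of \eqref{eq:X2}, we get
\[
\|\tilde\chi(x/R)(D-\xi_1)v\|\lesssim1/\rho+\jp s\sqrt t/R\lesssim\jp sd/R .
\]
Inserting these bounds in \eqref{eq:Ev} proves \eqref{eq:init}.

Now let $x'$ be the spatial centre of $\phi'$, and put $M=L^{1/8}(d+\sqrt{R'})$. Let $Y$ be a smooth cutoff supported in $|x-x'|\le2M$ and equal to $1$ on $|x-x'|\le M$. Then
\[
\|(1-Y)X_{R'}^*\phi'\|+\sqrt t\,\|[Y,\Lambda]\|\lesssim L^{-1/8},
\]
and Lemma \ref{lem:trans} gives
\[
|\jp{U\phi,\phi'}|^2\lesssim L^{-1/4}+\int\|Yf_\kappa\|^2d\nu .
\]
For $\kappa$ outside an interval of length $3M/t$, the support of $Y$ is at distance at least $M$ from the sphere $|x-y|=R_1+2t\kappa$. By Proposition \ref{pro:shell} and \eqref{eq:init}, these $\kappa$ contribute
\[
\lesssim L^\sigma(d/M)^{1-\sigma}\le L^{-1/10}.
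\]
The remaining $\kappa$ contribute $\lesssim\|\one_J(H)f\|^2$, for an interval $J$ with $|J|\lesssim M/t$. By \eqref{eq:range},
\[
\rho|J|\lesssim L^{1/8}\big(\sqrt{R/t}+R/t+\sqrt{RR'}/t\big)\lesssim L^{-1/8}.
\]
So \eqref{eq:band} bounds their contribution by $L^{-1/48}$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:unit}]
We treat each family separately. A \emph{box} is a pair $Q=(R,I)$, with $I$ a dyadic time interval of length $R$. Put
\[
T_Qf=\one_I(t)\,X_Re^{-itH}\psi(H)f,\qquad B=L^pL^q .
\]
The functions $\chi(x/R)$ have bounded overlap, and $p\le q$. It is therefore enough to prove $\sum_Q\|T_Qf\|_B^p\lesssim\|f\|^p$. Equivalently, we must show that the matrix $(T_{Q'}T_Q^*)$ is bounded from $\ell^{p'}(B')$ to $\ell^p(B)$.

\emph{Square summation with a small loss.} For every admissible $(\tilde p,\tilde q)$, including the endpoint,
\begin{equation}\label{eq:box}
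\|T_Qf\|_{L^{\tilde p}L^{\tilde q}}^2\lesssim\frac1R\int_I\|\jp{x/R}^{-1}e^{-itH}\psi(H)f\|^2dt\lesssim\|f\|^2 .
\end{equation}
For a non-central family, use \eqref{eq:X}, Lemma \ref{lem:comm} and the free estimates, starting from a time in $I$ at which $\|T_Qf(t)\|^2$ does not exceed its mean. For the central family, use Lemma \ref{lem:comm} and Sobolev embedding in $x$ and in $t$. By \eqref{eq:smoo}, for any interval $\mathcal I$ of length $T\ge R$,
\begin{equation}\label{eq:l2}
\sum_{I\subset\mathcal I}\|T_{(R,I)}f\|_B^2\lesssim(T/R)^{2\sigma}\|f\|^2 .
\end{equation}

\emph{Decay of the entries.} Let $L=\max(\operatorname{dist}(I,I'),R,R')/\min(R,R')$. We claim that
\begin{equation}\label{eq:entry}
\|T_{Q'}T_Q^*\|_{B'\to B}\lesssim L^{-\alpha_1},\qquad\alpha_1=\alpha_1(n,p)>0 .
\end{equation}
For the central family, interpolate the bound on $\|U\|$ in Lemma \ref{lem:pack} with the uniform bound $U:L^{2n/(n+2)}\to L^{2n/(n-2)}$.

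For the other families we apply Lemma \ref{lem:inv} twice; its first hypothesis holds, up to a constant, by \eqref{eq:X}. Let $t\in3I$, and let $\phi$ be a packet of width at most $\sqrt R$. Lemmas \ref{lem:pack} and \ref{lem:inv} give
\[
\|T_{Q'}\,e^{itH}\psi(H)X_R^*\phi\|_{L^{p_0}}\lesssim L^{-\alpha/100}.
\]
Hence, if $\|F\|_{L^{p_0'}}\le1$, the vector $f=T_{Q'}^*F$ satisfies $\|f\|\lesssim1$ and
\[
|\jp{X_Re^{-itH}\psi(H)f,\phi}|\lesssim L^{-\alpha/100}.
\]
A second use of Lemma \ref{lem:inv} gives $\|T_QT_{Q'}^*F\|_{L^{p_0}}\lesssim L^{-\alpha^2/100}$. Interpolating with the endpoint case of \eqref{eq:box}, we obtain \eqref{eq:entry}. Note that $\alpha_1$ does not depend on $\sigma$.

\emph{Summation.} Fix $R,R'$. For dyadic $T\ge\max(R,R')$, let $S_T$ be the part of the matrix made of the pairs $(R,I),(R',I')$ whose dyadic ancestors of length $T$ coincide or are adjacent. Put $S_T=0$ for smaller $T$. The matrix $S_T$ is block tridiagonal. By \eqref{eq:l2}, its norm from $\ell^2(B')$ to $\ell^2(B)$ is $\lesssim L^{2\sigma}$, where now $L=T/\min(R,R')$. By \eqref{eq:entry}, the entries of $S_T-S_{T/2}$ are $\lesssim L^{-\alpha_1}$.

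Let $S^{(L)}$ be the sum of the matrices $S_T-S_{T/2}$ over all $R,R',T$ with a given value of $L$. The full matrix is $\sum_LS^{(L)}$. Only $O(1+\log L)$ ratios $R'/R$ occur in $S^{(L)}$, so
\[
\|S^{(L)}\|_{\ell^2(B')\to\ell^2(B)}\lesssim L^{3\sigma},\qquad\|S^{(L)}\|_{\ell^1(B')\to\ell^\infty(B)}\lesssim L^{-\alpha_1}.
\]
By interpolation, its norm from $\ell^{p'}(B')$ to $\ell^p(B)$ is $\lesssim L^{(6\sigma-\alpha_1(p-2))/p}$. This is summable over dyadic $L$ when $6\sigma<\alpha_1(p-2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:str}]
Choose an admissible $(p_1,q_1)$ with $2<p_1<\min(p,p_0)$, and take $\sigma$ as in Proposition \ref{pro:unit} for this couple.

For (ii), the proof of Theorem \ref{thm:ac} shows that \eqref{eq:far} and \eqref{eq:near} hold at each point of $K$, after scaling. Cover $K$ by finitely many of the corresponding intervals, apply Proposition \ref{pro:unit}, and interpolate with the conservation of mass.

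For (i), we may assume by scaling that $E\in\{0,1\}$. For every $k>0$ with $k^2\ge E$, the potentials \eqref{eq:scale} satisfy \eqref{eq:size} with $E=1$. If $\delta$ is small, they satisfy \eqref{eq:far} with $r_0=1$, and by Hardy's inequality \eqref{eq:form} with $C_0=1$. To check \eqref{eq:near}, let $f$ be a unit vector in the spectral subspace $J_3$ of the rescaled operator. Hardy's inequality gives
\[
\int(|A|^2+|V|)|f|^2\le C\delta,\qquad\|(\Delta+1)f\|_{H^{-1}}\le C(\ell+\delta).
\]
Separating the frequencies with $||\xi|^2-1|\le b$, we get
\[
\|f\|_{H^1(|x|\le2)}\le Cb^{1/2}+C(\ell+\delta)/b .
\]
So \eqref{eq:near} holds if $b$, and then $\ell$ and $\delta$, are small in terms of $n$ and $p$.

Thus Proposition \ref{pro:unit} applies uniformly in $k$. Return to the original operator and write $f=\sum f_j$, with $f_j=\one_{[4^j,4^{j+1})}(H)f$. Here $j\ge0$ if $E=1$. If $E=0$, then $j\in\mathbb Z$, and $H$ is nonnegative with trivial kernel. Each dyadic interval is covered by boundedly many intervals $k^2J_1$, so
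\[
\|e^{-itH}f_j\|_{L^{p_1}L^{q_1}}\lesssim\|f_j\| .
\]
Let $P_l$ be the usual Littlewood--Paley projections, homogeneous if $E=0$ and inhomogeneous if $E=1$. The forms of $H+E$ and $-\Delta+E$ are comparable. Hence $\|P_le^{-itH}f_j\|\lesssim2^{-|j-l|}\|f_j\|$ for all $t$. By H\"older's inequality,
\[
\|P_le^{-itH}f_j\|_{L^pL^q}\lesssim2^{-(1-p_1/p)|j-l|}\|f_j\| .
\]
Since $\|u\|_{L^pL^q}^2\lesssim\sum_l\|P_lu\|_{L^pL^q}^2$, Young's inequality for sequences gives \eqref{eq:str}.
\end{proof}

\section{Proof of Theorem \ref{thm:end}}

We may assume that $\delta$ is small. Let $\|\cdot\|_Z$ denote either the norm of $L^{2n/(n-2)}$ or $\||x|^{-1}\cdot\|$, and suppose that the corresponding estimate holds with constant $C_1$. Duhamel's formula for $e^{-it}f$ on $[0,T]$ gives
\begin{equation}\label{eq:test}
\|f\|_Z\le C_1\big(T^{-1/2}\|f\|+T^{1/2}\|(H-1)f\|\big).
\end{equation}
The same inequality holds after any rescaling \eqref{eq:scale}. We contradict it by a magnetic version of the von Neumann--Wigner construction \cite{NW}. A divergence free potential does not reflect a radial wave at first order, so the reflection is made to pass through an auxiliary plane wave.

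Here $r=|x|$. Choose real $b_1,b_2\in C_c^\infty(\{1<r<2\})$ with disjoint supports, such that $|\hat x\cdot e_i|\le9/10$ on $\supp b_i$ and
\[
\int_1^2(b_1^2+b_2^2)(r\omega)\,\frac{dr}r=1\qquad\text{for all }|\omega|=1 .
\]
Products of radial and angular cutoffs will do. Given a large integer $N$, put $R=4^N$ and $\gamma=N^{-1/2}$. Define
\[
b(x)=\sum_{j=0}^{N-1}(b_1+b_2)\Big(\frac x{2^jR}\Big),\qquad h(r\omega)=\int_0^rb(r'\omega)^2\,\frac{dr'}{r'},\qquad a=r^{-\frac{n-1}2}e^{-\gamma h}.
\]
Then $h=0$ for $r\le R$, and $h=N$ for $r\ge2^NR$. The derivatives of $h$ of order $k\ge1$ are $O(r^{-k})$, uniformly in $N$. On the support of a dilate of $b_i$ we write $e=e_i$, $s=e\cdot x$ and $\mu=e\cdot\hat x$.

Let $S$ be the smooth real radial solution of $(\Delta+1)S=0$, normalized so that
\[
S=r^{-\frac{n-1}2}\big(\cos\varphi+O(1/r)\big),\qquad S'=-r^{-\frac{n-1}2}\big(\sin\varphi+O(1/r)\big),
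\]
where $\varphi=r-(n-1)\pi/4$. Set
\begin{gather*}
u_0=e^{-\gamma h}S,\qquad u_1=\sqrt\gamma\,ab\cos s,\qquad c_1=\frac{2\sqrt\gamma\,b}r,\qquad c_2=-\frac{2\sqrt\gamma\,e\cdot\nabla(ab)}a,\\
\Psi=\frac{c_1\cos\varphi\sin s+c_2\sin\varphi\cos s}{1-\mu^2},\qquad A_N=\dv\big[\Psi\,(\hat x\otimes e-e\otimes\hat x)\big],
\end{gather*}
the divergence being taken in the second index. By antisymmetry $\dv A_N=0$, and $|A_N|\le C\sqrt\gamma/r$. Up to errors $O(r^{-2})$,
\[
A_N\cdot\hat x=c_1\cos\varphi\cos s-c_2\sin\varphi\sin s,\qquad A_N\cdot e=c_1\sin\varphi\sin s-c_2\cos\varphi\cos s .
\]
Up to errors $O(ar^{-2})$,
\begin{gather*}
(\Delta+1)u_0=\sqrt\gamma\,abc_1\sin\varphi,\qquad(\Delta+1)u_1=ac_2\sin s,\\
2A_N\cdot\nabla u_0=-2a\sin\varphi\,(A_N\cdot\hat x),\qquad2A_N\cdot\nabla u_1=-2\sqrt\gamma\,ab\sin s\,(A_N\cdot e).
\end{gather*}
Let $H_N=-\Delta+2iA_N\cdot\nabla+|A_N|^2$. In $(H_N-1)(u_0+iu_1)$, the terms with phases $\pm\varphi$ and $\pm s$ cancel. What is left is
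\[
\sum_\Theta d_\Theta e^{i\Theta}+O(ar^{-2}),\qquad\Theta\in\{\pm\varphi\pm2s,\ \pm2\varphi\pm s\}.
\]
The amplitudes $d_\Theta$ are supported in $\supp b$, and their derivatives of order $k\ge0$ are $O(ar^{-1-k})$. There we have $|\nabla\Theta|^2-1=4\pm4\mu\ge2/5$. So the function
\[
u=u_0+iu_1-\sum_\Theta\frac{d_\Theta e^{i\Theta}}{|\nabla\Theta|^2-1}
\]
satisfies $|(H_N-1)u|\le Car^{-2}\one_{R\le r\le2^NR}$. It equals $S$ for $r\le R$ and $e^{-\sqrt N}S$ for $r\ge2^NR$.

Take $T=R^2$ and $f_N=\chi(x/T)u$, where $\chi\in C_c^\infty$ equals $1$ on the unit ball. Then $\|f_N\|_Z\ge c>0$, while
\[
\|f_N\|^2\le C\big(2^NR+Te^{-2\sqrt N}\big),\qquad\|(H_N-1)f_N\|^2\le C\big(R^{-3}+T^{-1}e^{-2\sqrt N}\big).
\]
Hence the right side of \eqref{eq:test}, for $H_N$ and $f_N$, tends to $0$.

To obtain a single potential, put $A(x)=\sum_{N\ge N_0}k_NA_N(k_Nx)$, with $N_0$ large and $k_N\downarrow0$ so fast that the supports are disjoint. Then $A$ is smooth and divergence free, $|A|\le\delta/|x|$, and $A=o(1/|x|)$.

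We choose the $k_N$ inductively so that, after the rescaling \eqref{eq:scale} with $k=k_N$, the later terms vanish on $\supp f_N$ and the earlier ones are supported in a ball about $0$ as small as we please. For the rescaled operator,
\[
(H-1)f_N=(H_N-1)f_N+F_N,
\]
and by Hardy's inequality we can arrange $\|F_N\|_{H^{-1}}\le1/T$. Let $g_N=(H+1)^{-1}F_N$. Then $\|g_N\|_{H^1}\le C/T$ and
\[
(H-1)(f_N-g_N)=(H_N-1)f_N+2g_N .
\]
So $f_N-g_N$ violates \eqref{eq:test} for large $N$. \qed

\begin{thebibliography}{99}

\bibitem{Ag} S. Agmon, \emph{Spectral properties of Schr\"odinger operators and scattering theory}, Ann. Scuola Norm. Sup. Pisa 2 (1975).

\bibitem{AH} S. Agmon and L. H\"ormander, \emph{Asymptotic properties of solutions of differential equations with simple characteristics}, J. Analyse Math. 30 (1976).

\bibitem{Al} S. Alinhac, \emph{The null condition for quasilinear wave equations in two space dimensions I}, Invent. Math. 145 (2001).

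\bibitem{BV} P. B\'egout and A. Vargas, \emph{Mass concentration phenomena for the $L^2$-critical nonlinear Schr\"odinger equation}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Bo} J. Bourgain, \emph{On random Schr\"odinger operators on $\mathbb Z^2$}, Discrete Contin. Dyn. Syst. 8 (2002).

\bibitem{CK} M. Christ and A. Kiselev, \emph{Absolutely continuous spectrum for one-dimensional Schr\"odinger operators with slowly decaying potentials: some optimal results}, J. Amer. Math. Soc. 11 (1998).

\bibitem{DA} P. D'Ancona, \emph{On large potential perturbations of the Schr\"odinger, wave and Klein--Gordon equations}, arXiv:1706.04840.

\bibitem{DFVV} P. D'Ancona, L. Fanelli, L. Vega and N. Visciglia, \emph{Endpoint Strichartz estimates for the magnetic Schr\"odinger equation}, J. Funct. Anal. 258 (2010).

\bibitem{DK} P. Deift and R. Killip, \emph{On the absolutely continuous spectrum of one-dimensional Schr\"odinger operators with square summable potentials}, Comm. Math. Phys. 203 (1999).

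\bibitem{De} S. Denisov, \emph{Absolutely continuous spectrum of multidimensional Schr\"odinger operator}, Int. Math. Res. Not. (2004).

\bibitem{EGS} M. B. Erdo\u gan, M. Goldberg and W. Schlag, \emph{Strichartz and smoothing estimates for Schr\"odinger operators with almost critical magnetic potentials in three and higher dimensions}, Forum Math. 21 (2009).

\bibitem{FG} L. Fanelli and A. Garc\'ia, \emph{Counterexamples to Strichartz estimates for the magnetic Schr\"odinger equation}, arXiv:0904.1129.

\bibitem{Go} M. Goldberg, \emph{Strichartz estimates for Schr\"odinger operators with a non-smooth magnetic potential}, arXiv:0804.0034.

\bibitem{GVV} M. Goldberg, L. Vega and N. Visciglia, \emph{Counterexamples of Strichartz inequalities for Schr\"odinger equations with repulsive potentials}, Int. Math. Res. Not. (2006).

\bibitem{JZ} Q. Jia and J. Zhang, \emph{Strichartz estimates for the Schr\"odinger equation in high dimensional critical electromagnetic fields}, arXiv:2412.02296.

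\bibitem{Ka} T. Kato, \emph{Growth properties of solutions of the reduced wave equation with a variable coefficient}, Comm. Pure Appl. Math. 12 (1959).

\bibitem{KT} M. Keel and T. Tao, \emph{Endpoint Strichartz estimates}, Amer. J. Math. 120 (1998).

\bibitem{KV} R. Killip and M. Visan, \emph{Nonlinear Schr\"odinger equations at critical regularity}, Clay Math. Proc. 17 (2013).

\bibitem{Ki} A. Kiselev, \emph{Imbedded singular continuous spectrum for Schr\"odinger operators}, J. Amer. Math. Soc. 18 (2005).

\bibitem{MMT} J. Marzuola, J. Metcalfe and D. Tataru, \emph{Strichartz estimates and local smoothing estimates for asymptotically flat Schr\"odinger equations}, J. Funct. Anal. 255 (2008).

\bibitem{Mi} H. Mizutani, \emph{Strichartz estimates for Schr\"odinger equations with slowly decaying potentials}, arXiv:1808.06987.

\bibitem{Mor} C. S. Morawetz, \emph{The decay of solutions of the exterior initial-boundary value problem for the wave equation}, Comm. Pure Appl. Math. 14 (1961).

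\bibitem{Mou} E. Mourre, \emph{Absence of singular continuous spectrum for certain self-adjoint operators}, Comm. Math. Phys. 78 (1981).

\bibitem{NW} J. von Neumann and E. Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. 30 (1929).

\bibitem{Pe} G. Perelman, \emph{Stability of the absolutely continuous spectrum for multidimensional Schr\"odinger operators}, Int. Math. Res. Not. (2005).

\bibitem{Re} C. Remling, \emph{The absolutely continuous spectrum of one-dimensional Schr\"odinger operators with decaying potentials}, Comm. Math. Phys. 193 (1998).

\bibitem{Si} B. Simon, \emph{Schr\"odinger operators in the twenty-first century}, in Mathematical Physics 2000, Imperial College Press (2000).

\bibitem{ST} G. Staffilani and D. Tataru, \emph{Strichartz estimates for a Schr\"odinger operator with nonsmooth coefficients}, Comm. Partial Differential Equations 27 (2002).

\bibitem{Ta} T. Tao, \emph{A sharp bilinear restriction estimate for paraboloids}, Geom. Funct. Anal. 13 (2003).

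\bibitem{TVV} T. Tao, A. Vargas and L. Vega, \emph{A bilinear approach to the restriction and Kakeya conjectures}, J. Amer. Math. Soc. 11 (1998).

\end{thebibliography}

\end{document}
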